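\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=30truemm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\step}[1]{\par\medskip\noindent$\blacktriangleright$ \emph{#1.}\ }

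\title[Central values of Artin twists over CM fields]{On the central values of Artin twists of Hecke $L$-functions over a CM field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\eta$ be an algebraic Hecke character of odd weight of a CM field $F$, and let $\rho$ be an Artin representation of $G_F$ which cuts out a CM field. We prove that $L(\rho\otimes\eta\nu,s)$ is holomorphic and non-zero at its centre for almost all $\nu$ in a natural group of ray class characters modulo $M$, for almost all $M$, with a power saving. The degree of $F$ and the dimension of $\rho$ are arbitrary. When $F$ is imaginary quadratic we also obtain $100\%$ non-vanishing in prime conductor for every Artin representation $\rho$. The proof uses the $p$-adic Hecke $L$-functions for many primes $p$ at once, together with a bound for the heights of critical values.
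\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article proves generic non-vanishing of central values for the $L$-functions which are interpolated by $p$-adic Artin $L$-functions over CM fields. Let $F$ be a CM field of degree $2d$, with maximal totally real subfield $F^+$ and a CM type $\Sigma_F$. An algebraic Hecke character $\eta$ of $F$ has \emph{type} $(w,\sr)\in\Z\times\Z^{\Sigma_F}$ if
\begin{equation}\label{eq:type}
\eta((\alpha))=\prod_{\sigma\in\Sigma_F}\sigma(\alpha)^{-w-r_\sigma}\,\overline{\sigma(\alpha)}^{\,r_\sigma}
\end{equation}
for all $\alpha\equiv1$ modulo some positive integer $N$; we then say that $\eta$ is \emph{defined modulo $N$}. It is \emph{critical} if $w+r_\sigma\ge1$ and $r_\sigma\ge0$ for all $\sigma$. The point $s=0$ is the centre of the functional equation of $L(\eta,s)$ when $w=1$. It lies in the region of absolute convergence when $w\ge3$. Every character of odd weight becomes critical with $w=1$ after a twist by a power of the norm, for a suitable $\Sigma_F$.

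\medskip
We first recall the background. Katz \cite{Ka} and Hida--Tilouine \cite{HT} interpolated the critical values $L(\eta,0)$ by a $p$-adic measure at each ordinary prime $p$. Kings and Sprang \cite{KS} extended this to all finite extensions of CM fields. Hara and Ochiai \cite{HO} combined the measures of Katz and Hida--Tilouine by Brauer induction. They obtained a $p$-adic $L$-function for the values $L(\rho\otimes\eta,0)$, where $\rho$ is an Artin representation of $G_F$, unramified at $p$, whose kernel cuts out a CM field $F_\rho$.

The central values are the most interesting ones, since they include those in the conjecture of Birch and Swinnerton-Dyer for CM abelian varieties. The Euler product does not prevent them from vanishing. Moreover Brauer induction presents $L(\rho\otimes\eta,s)$ only as a quotient of Hecke $L$-functions, so it does not even exclude a pole at the centre. One expects zeros to be rare in a family whose general member is not self-dual. We confirm this in arbitrary degree.

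\medskip
For an integer $M\ge1$, let $\Xi(M)$ be the group of ray class characters $\nu$ of $F$ modulo $M$ such that
\[
\nu((\alpha))=1\qquad\text{for all }\alpha\in\fr_{F^+}\text{ with }\mathrm{Norm}_{F^+/\Q}(\alpha)\equiv1\pmod M .
\]
This is the finite-order counterpart of the requirement in \eqref{eq:type} that $w$ be independent of $\sigma$. The group $\Xi(M)$ contains the ring class characters modulo $M$ and the base changes of the Dirichlet characters modulo $M$. If $F$ is imaginary quadratic, it consists of \emph{all} ray class characters modulo $M$.

\begin{thmA}\label{thm:A}
Let $\eta$ be a critical Hecke character of $F$ with $w=1$, and let $\rho$ be an Artin representation of $G_F$ such that $F_\rho$ is a CM field. Put
\[
R(M)=\frac1{\#\Xi(M)}\sum_{\nu\in\Xi(M)}\bigl|\ord_{s=0}L(\rho\otimes\eta\nu,s)\bigr| .
\]
\begin{enumerate}[label={\upshape(\arabic*)}]
\item For every $c<1/(10d+20)$ we have $\sum_{p\le X}R(p)\ll X^{1-c}$, where $p$ runs over the primes which split completely in $F$.
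\item For every $\varepsilon>0$ there is $\delta>0$ such that $R(M)\le M^{-\delta}$ for all $M$ outside a set of upper density at most $\varepsilon$.
\end{enumerate}
In particular, as $M\to\infty$ in a set of density one, $L(\rho\otimes\eta\nu,s)$ is holomorphic and non-zero at its centre for $100\%$ of the characters $\nu\in\Xi(M)$.
\end{thmA}

Over an imaginary quadratic field, we can drop the condition on $F_\rho$ for twists of prime conductor.

\begin{thmA}\label{thm:B}
Let $F$ be imaginary quadratic, let $\eta$ be a critical Hecke character of $F$ with $w=1$, and let $\rho$ be any Artin representation of $G_F$. Let $\mathcal C(X)$ be the set of ray class characters of $F$ whose conductor is a prime ideal of norm at most $X$. The proportion of $\nu\in\mathcal C(X)$ for which $L(\rho\otimes\eta\nu,s)$ is holomorphic and non-zero at $s=0$ tends to $1$ as $X\to\infty$.
\end{thmA}

Let $F_M/F$ be the abelian extension with character group $\Xi(M)$.

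\begin{corA}\label{cor:C}
\begin{enumerate}[label={\upshape(\arabic*)}]
\item Let $B$ be an abelian variety over $F$ with complex multiplication defined over $F$, and let $K\supset F$ be a CM field. For every $\varepsilon>0$ there is $\delta>0$ such that
\[
\ord_{s=1}L(B/KF_M,s)\le [F_M:F]\,M^{-\delta}
\]
for all $M$ outside a set of upper density at most $\varepsilon$.
\item Let $E$ be an elliptic curve with complex multiplication by an imaginary quadratic field $F$, defined over any number field $K\supset F$. Then $L(E/K,\nu\circ\mathrm{Norm}_{K/F},1)\ne0$ for $100\%$ of the ray class characters $\nu$ of $F$ of prime conductor.
\end{enumerate}
\end{corA}

These results are unconditional. No form of the Iwasawa main conjecture is used.

\subsubsection*{{\bf Strategy of the proof}}
Brauer induction reduces Theorem~\ref{thm:A} to a single Hecke character $\lambda$ of a CM field $K\supset F$. Suppose for simplicity that $M=p$ is a completely split prime. Up to finitely many twists, the elements of $\Xi(p)$ are the Teichm\"uller lifts $\omega_p(\xi^a)$ of a lattice of Hecke characters $\xi^a$, $a\in\Z^{d+1}$, which does not depend on $p$. The $p$-adic Hecke $L$-function gives the implication
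\[
L(\lambda\,\omega_p(\xi^a),0)=0\quad\Longrightarrow\quad p\text{ divides the algebraic part of }L(\lambda\xi^a,0).
\]
The value on the right is non-central, hence non-zero, and it \emph{does not depend on $p$}. If the coordinates of $a$ are at most $J$, its height is $O(J\log J)$. So it is divisible by only about $J$ primes of size $Y$, and this is a power saving when $J=Y^{1-\theta}$.

Such small $a$ form a tiny part of $\Xi(p)$. However, the vanishing of a central value is invariant under Galois conjugation, and a Galois-stable set has almost the same density among the small $a$ as among all $a$. This proves (1). The height grows only logarithmically with the conductor of an auxiliary twist. For a general $M$ we may therefore run the argument at one large prime factor of $M$, and this proves (2).

\subsubsection*{{\bf Comparison with preceding results}}
For the $L$-function of an elliptic curve over $\Q$, Rohrlich \cite{Ro} combined Galois conjugation with analytic estimates in cyclotomic towers. Chinta \cite{Ch} proved non-vanishing for all twists of large prime conductor $p$ and order at least $p^{7/8+\varepsilon}$. His theorem is the closest precedent for ours, and we owe the use of Galois conjugation to these works. Mollified moments give positive proportions in families of small degree; see \cite{YZ} for ray class characters of imaginary quadratic fields. Such methods need the family to be large compared with the conductor. In degree four, even the existence of infinitely many non-vanishing Dirichlet twists is a recent theorem \cite{RY}. In Theorem~\ref{thm:A}(1) the family has about $p^{d+1}$ members, while the conductor is about $p^{2d\dim\rho}$, and the saving does not depend on $\rho$.

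The congruence used above is the analogue of the classical congruence $B_{1,\omega^{k-1}}\equiv B_k/k$. For a \emph{fixed} prime $p$, the passage between higher weights and twists of $p$-power conductor appears in the work of Greenberg \cite{Gr}. It gives non-vanishing in high degree in \cite{DJR}. Congruences modulo a prime dividing the \emph{order} of the twist are used in \cite{FKK,KN} for characters of fixed order. For self-dual characters of CM fields in towers, see \cite{BHTY} and its references. What is added here is that the prime varies, and that the exceptional primes are counted by a height bound.

The method has limits. It does not remove the main conjecture from the hypotheses of \cite{HO}. It says nothing about the cyclotomic or the self-dual twists alone, since these have density zero in $\Xi(M)$. Finally, we assume in Theorem~\ref{thm:A} that $F_\rho$ is a CM field because our bound for denominators (Appendix~\ref{app}) uses Hilbert modular forms.

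\subsubsection*{{\bf Notation}}
Number fields are subfields of $\Qb\subset\C$, and $\Zb$ is the ring of all algebraic integers. We write $\fr_K$ for the ring of integers of $K$, $G_K$ for its absolute Galois group and $\cN$ for the absolute norm. Hecke characters are functions on ideals with values in $\Qb^\times$; a character of type $(w,\sr)$ has absolute value $\cN^{-w/2}$. The primitive $L$-function is $L(\chi,s)$, and $L_N(\chi,s)$ is obtained by deleting the Euler factors at the primes dividing $N$. A finite extension $K$ of $F$ carries the induced type $\Sigma_K=\{\sigma:\sigma|_F\in\Sigma_F\}$, and $\chi_K=\chi\circ\mathrm{Norm}_{K/F}$. We use multi-index notation, with $\st=(1,\dots,1)$ and $|\sr|=\sum_\sigma r_\sigma$. A \emph{split prime} is a rational prime which splits completely in $F$.

\section{Critical values of Hecke $L$-functions for CM fields}\label{sec:2}

\subsection{General settings}
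In Sections~\ref{sec:2} and~\ref{sec:3} we fix a CM field $K\supset F$ and a critical Hecke character $\lambda$ of $K$ with $w=1$. Implied constants may depend on these data and on the choices made below.

The torus $\C^{\Sigma_K}/\Sigma_K(\fr_K)$ is an abelian variety defined over $\Qb$. Choose $C_\sigma\in\C^\times$ such that the differentials $C_\sigma\,du_\sigma$ $(\sigma\in\Sigma_K)$ are defined over $\Qb$. For a Hecke character $\chi$ of $K$ of type $(w,\sr)$ put
\[
\Omega(\chi)=\prod_{\sigma\in\Sigma_K}C_\sigma^{w+2r_\sigma}(2\pi i)^{-r_\sigma}.
\]
This is multiplicative in $\chi$. If $\chi$ is critical and defined modulo $N$, then
\begin{equation}\label{eq:A}
A_N(\chi)=\prod_{\sigma\in\Sigma_K}\Gamma(w+r_\sigma)\cdot\frac{L_N(\chi,0)}{\Omega(\chi)}
\end{equation}
is an algebraic number \cite{Sh,Ka}. We write $A(\chi)$ for the same expression with $L$ in place of $L_N$. Both are non-zero when $w\ge3$.

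Let $u\equiv1\pmod 3$ be a unit of $F$. Then $u/\bar u$ is a root of unity congruent to $1$ modulo $3$, so $u\in F^+$. Its norm to $\Q$ is congruent to $1$ modulo $3$, so it equals $1$. Hence the right-hand side of \eqref{eq:type} is trivial on $u$, and every type is the type of a Hecke character of $F$ defined modulo $3$. Choose such characters $\xi_0,\dots,\xi_d$ whose types form the standard basis of $\Z\times\Z^{\Sigma_F}=\Z^{d+1}$, with $\xi_0$ of type $(1,0)$. Then $\xi^a=\prod_i\xi_i^{a_i}$ has type $a$.

Let $H$ be a finite Galois extension of $\Q$ containing $K$ and the values of $\lambda,\xi_0,\dots,\xi_d$.

\subsection{Conjugates and heights of critical values}
We use Deligne's conjecture \cite{De} for Hecke characters of CM fields.

\begin{thm}[Blasius \cite{Bl}; see also \cite{Ku}]\label{thm:Bl}
Let $\chi$ be a critical Hecke character of $K$ with values in a number field $E$, and let $c^+(\chi)\in(E\otimes\C)^\times$ be its Deligne period. Then $(L(\tau\chi,0))_{\tau\colon E\to\C}\in E\cdot c^+(\chi)$. In particular $L(\chi,0)=0$ implies $L(\tau\chi,0)=0$ for all $\tau\in G_\Q$.
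\end{thm}

\begin{pro}[Height bound]\label{pro:height}
There is a constant $C$ with the following property. Let $J\ge1$ and $N\ge3$. Let $\nu$ be a ray class character of $F$, let $a\in\Z^{d+1}\cap[2,2J]^{d+1}$, and suppose that $\chi=\lambda(\nu\xi^a)_K$ is defined modulo $N$. Then some positive integer multiple of $A_N(\chi)$ is a non-zero algebraic integer whose conjugates all have absolute value at most $(JN)^{CJ}$.
\end{pro}

\begin{proof}
The type $(w,\sr)$ of $\chi$ satisfies $w\ge3$ and $w+|\sr|\ll J$. So $A_N(\chi)\ne0$, and by Theorem~\ref{thm:den} it has a denominator at most $N^{O(J)}$. It remains to bound the conjugates of $A_N(\chi)$.

\step{Factorisation of the period}
Let $E\supset H$ contain the values of $\nu$. We recall the description of $c^+$ in \cite[Proposition 8.16]{De}; see also \cite[Chapter II]{Sc}. For a Hecke character $\phi$ of $K$ with values in $E$, choose bases of the de Rham and Betti realisations of its motive. The comparison isomorphisms give periods $p(\phi;\sigma,\tau)\in\C^\times$, indexed by embeddings $\sigma$ of $K$ and $\tau$ of $E$. They are multiplicative in $\phi$ if we use tensor products of bases. Put $P(\phi)_\tau=\prod_{\sigma\in\tau\Sigma_K}p(\phi;\sigma,\tau)$. With the appropriate normalisation of $p$, the period $c^+(\phi)$ of a critical $\phi$ is the product of $P(\phi)$ and a factor which depends only on $K$ and $\Sigma_K$. We may therefore take
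\[
c^+(\chi)_\tau=c^+(\lambda)_\tau\,P(\nu_K)_\tau\prod_iP(\xi_{i,K})_\tau^{a_i}\qquad(\tau\in G_\Q),
\]
where $c^+(\lambda)_\tau$ and $P(\xi_{i,K})_\tau$ are chosen once and depend only on $\tau|_H$.

The de Rham realisation of $\nu_K$ is generated by an element $x\in(E\otimes\overline K)^\times$ on which $G_K$ acts by roots of unity. Up to inversion, $p(\nu_K;\sigma,\tau)$ is $(\tau\otimes\tilde\sigma)(x)$ for an extension $\tilde\sigma$ of $\sigma$ to $\overline K$. A change of $\tilde\sigma$ multiplies it by a root of unity. Hence $P(\nu_K)_1$ is algebraic, and $\tau(P(\nu_K)_1)/P(\nu_K)_\tau$ is a root of unity.

\step{The conjugates}
Put $b=c^+(\lambda)_1/\Omega(\lambda)$ and $b_i=P(\xi_{i,K})_1/\Omega(\xi_{i,K})$. Then
\[
A_N(\chi)=\prod_\sigma\Gamma(w+r_\sigma)\cdot\frac{L_N(\chi,0)}{c^+(\chi)_1}\cdot P(\nu_K)_1\cdot b\prod_ib_i^{a_i}.
\]
Taking $\nu=1$ and varying $a$, we see that $b$ and the $b_i$ are algebraic. Theorem~\ref{thm:Bl} holds for $L_N$ as well, because the deleted Euler factors lie in $E$. It gives
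\[
|\tau(A_N(\chi))|=\prod_\sigma\Gamma(w+r_\sigma)\cdot|L_N(\tau\chi,0)|\cdot
\left|\frac{\tau(b)}{c^+(\lambda)_\tau}\right|\prod_i\left|\frac{\tau(b_i)}{P(\xi_{i,K})_\tau}\right|^{a_i}.
\]
The quotients on the right take finitely many values. Also $|L_N(\tau\chi,0)|\le\zeta_K(3/2)$, since $w\ge3$. The right-hand side is thus at most $(2J)^{O(J)}$.
\end{proof}

\subsection{Congruences between central and non-central values}
Let $p$ be an odd prime and $\iota\colon\Qb\to\Qb_p$ an embedding. Let $\chi$ be a Hecke character defined modulo $N$, with values in a number field unramified at $p$. For $\fa$ prime to $Np$, let $\omega_\iota(\chi)(\fa)\in\Qb$ be the root of unity of order prime to $p$ such that
\[
\iota\bigl(\omega_\iota(\chi)(\fa)\bigr)\equiv\iota(\chi(\fa))\pmod p .
\]
The \emph{Teichm\"uller lift} $\omega_\iota(\chi)$ is a ray class character modulo $Np$. It is multiplicative in $\chi$, and
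\begin{equation}\label{eq:teich}
\omega_{\iota\circ\tau}(\chi)=\tau^{-1}\omega_\iota(\chi)\qquad\text{if $\tau\in G_\Q$ fixes the values of $\chi$.}
\end{equation}

If $p$ is a split prime, the embeddings $\iota\circ\sigma$ of $F$ induce distinct primes. Hence $\Sigma_K$ is $p$-ordinary for \emph{every} $\iota$. Let $\Sigma_{K,p}$ be the set of primes of $K$ induced by the $\iota\circ\sigma$ with $\sigma\in\Sigma_K$, and let $\Sigma_{K,p}^c$ be the set of the other primes above $p$. For $\chi$ unramified above $p$ put
\begin{equation}\label{eq:eul}
\mathrm{Eul}(\chi)=\prod_{v\in\Sigma_{K,p}}\bigl(1-\chi(v)^{-1}\cN v^{-1}\bigr)\prod_{v\in\Sigma^c_{K,p}}\bigl(1-\chi(v)\bigr).
\end{equation}
Let $\Gamma_K$ be the Galois group of the composite of all $\Z_p$-extensions of $K$. Fix an even integer $N_0$, divisible by the discriminant of $K$, such that the $C_\sigma du_\sigma$ form a basis of the N\'eron differentials at all places prime to $N_0$.

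\begin{thm}[Katz \cite{Ka}, Hida--Tilouine \cite{HT}; see {\cite[Theorem 2.5]{HO}}]\label{thm:KHT}
Let $p\nmid N_0$ be a split prime, and let $\psi$ be a ray class character of $K$ of order prime to $p$. There is $L_p(\psi)\in\mathcal O_{\C_p}[[\Gamma_K]]$ with the following property. If $\chi$ is critical and the $p$-adic Galois character attached to $\chi\psi^{-1}$ factors through $\Gamma_K$, then
\[
(\chi\psi^{-1})(L_p(\psi))=u_\chi\cdot\iota\bigl(e_\chi\,A(\chi)\bigr).
\]
Here $u_\chi$ is a $p$-adic unit and $e_\chi\in\Qb$ is a product of local factors at $p$. If $\chi$ is unramified above $p$, then $e_\chi=\mathrm{Eul}(\chi)$.
\end{thm}

We have absorbed the $p$-adic period and the elementary constants of \emph{loc.\ cit.}\ into $u_\chi$.

\begin{pro}\label{pro:cong}
Let $p\nmid N_0N$ be a split prime and $\iota$ any embedding. Let $\chi$ be a Hecke character of $K$ defined modulo $N$, with $w\ge3$ and all $r_\sigma\ge1$. Let $\chi'$ be a critical Hecke character of $K$ defined modulo $Np$. Suppose that both take values in a number field unramified at $p$, and that $\iota\chi\equiv\iota\chi'\pmod p$. If $L(\chi',0)=0$, then $\iota(A_N(\chi))\in p\,\mathcal O_{\C_p}$.
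\end{pro}

\begin{proof}
Put $\psi=\omega_\iota(\chi)=\omega_\iota(\chi')$. The Galois characters attached to $\chi\psi^{-1}$ and $\chi'\psi^{-1}$ take values in $1+p\mathcal O$ for a finite unramified extension $\mathcal O$ of $\Z_p$. This group is a free $\Z_p$-module, so both characters factor through $\Gamma_K$. They are congruent modulo $p$, and hence so are their values on $L_p(\psi)$. The value at $\chi'\psi^{-1}$ is zero. Therefore $p$ divides $\iota(\mathrm{Eul}(\chi)A(\chi))$.

Let $v\in\Sigma_{K,p}$, and apply \eqref{eq:type} to generators of powers of $v$ and $\bar v$. We find
\begin{equation}\label{eq:val}
\ord_p\,\iota\bigl(\chi(v)^{-1}\cN v^{-1}\bigr)=\sum_\sigma(w+r_\sigma-1),\qquad \ord_p\,\iota(\chi(\bar v))=\sum_\sigma r_\sigma,
\end{equation}
where $\sigma$ runs over the embeddings inducing $v$. Both numbers are positive, so $\iota(\mathrm{Eul}(\chi))$ is a unit. Finally $A_N(\chi)/A(\chi)$ is a product of factors $1-\chi(\mathfrak l)$ with $\mathfrak l\nmid p$, and these are $p$-integral.
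\end{proof}

\section{Counting the primes at which central values vanish}\label{sec:3}

\subsection{Teichm\"uller coordinates on the family}
It is convenient to enlarge $\Xi(M)$ slightly. Let $\Xi^*(M)$ be the group of ray class characters of $F$ modulo $3M$ which are trivial on $(\alpha)$ whenever
\begin{equation}\label{eq:star}
\alpha\in\fr_{F^+},\qquad\alpha\equiv1\pmod3,\qquad\mathrm{Norm}_{F^+/\Q}(\alpha)\equiv1\pmod M .
\end{equation}
It contains $\Xi(M)$ with index at most $3^{3d}$. Indeed, to cut out $\Xi(M)$ we impose triviality on the kernel of $(\fr_F/3M)^\times\to(\fr_F/M)^\times$, which has order at most $3^{2d}$. We then drop the congruence modulo $3$ in \eqref{eq:star}, which costs at most $3^d$.

Let $h$ be the order of the ray class group of $F$ modulo $3$. Fix a positive integer $N_1$ which is divisible by $3hN_0$ and by the discriminant of $H$, and such that $\lambda$ is defined modulo $N_1$. For each split prime $p\nmid N_1$ fix an embedding $\iota_p$, and put
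\[
\omega_p=\omega_{\iota_p},\qquad n_p=h(p-1).
\]
Since $\iota_p$ maps all conjugates of $F$ into $\Q_p$, the order of $\omega_p(\xi^a)$ divides $n_p$.

\begin{lem}\label{lem:coord}
If $p\nmid N_1M$ is a split prime, then $(\nu,a)\mapsto\nu\,\omega_p(\xi^a)$ is a surjective homomorphism
\[
\Xi^*(M)\times(\Z/n_p)^{d+1}\longrightarrow\Xi^*(pM).
\]
\end{lem}

\begin{proof}
For $\alpha\in\fr_{F^+}$ with $\alpha\equiv1\pmod 3$ we have $\xi^a((\alpha))=\mathrm{Norm}_{F^+/\Q}(\alpha)^{-a_0}$. So the image lies in $\Xi^*(pM)$.

Conversely let $\mu\in\Xi^*(pM)$. Its values on the $\alpha\equiv1\pmod{3M}$ define a character of $(\fr_F/p)^\times=\prod_{\sigma\in\Sigma_F}(\mathbb F_p^\times\times\mathbb F_p^\times)$. This character is the Teichm\"uller lift of $\prod_\sigma\sigma(\alpha)^{-u_\sigma}\overline{\sigma(\alpha)}^{\,r_\sigma}$ for some integers $u_\sigma,r_\sigma$. It is trivial on the elements of norm one in $(\fr_{F^+}/p)^\times$, so $u_\sigma-r_\sigma$ is congruent modulo $p-1$ to an integer $w$ independent of $\sigma$. With $a=(w,\sr)$, the character $\nu=\mu\,\omega_p(\xi^a)^{-1}$ is defined modulo $3M$ and lies in $\Xi^*(pM)$. Any $\alpha$ as in \eqref{eq:star} can be changed modulo $3M$ so that $\alpha\equiv1\pmod p$. Hence $\nu\in\Xi^*(M)$.
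\end{proof}

\subsection{Galois-stable sets and small weights}
For integers $m,J\ge1$, let $\beta$ be the probability distribution of $(2,\dots,2)+x+y$, where $x$ and $y$ are independent and uniform in $\{0,\dots,J-1\}^m$. It is supported in $\Z^m\cap[2,2J]^m$. For $Z\subset(\Z/n)^m$ we write $\beta(Z)$ for the measure of the inverse image of $Z$.

\begin{lem}\label{lem:equi}
Let $J\le n$ and $g\mid n$. Suppose that $Z\subset(\Z/n)^m$ is stable under multiplication by the group $U=\{u\in(\Z/n)^\times:u\equiv1\bmod g\}$. Then
\[
\left|\frac{\#Z}{n^m}-\beta(Z)\right|\ll_m J^{-1/2}+g^{1/2}(n/J)^mJ^{-1/5}.
\]
\end{lem}

\begin{proof}
Expand the indicator function of $Z$ as $\sum_xc(x)e^{2\pi i\,x\cdot a}$, with $x\in(\frac1n\Z/\Z)^m$. Then $c(0)=\#Z/n^m$ and $\sum_x|c(x)|^2\le1$. The quantity to be estimated is at most
\[
\sum_{x\ne0}|c(x)|\prod_{i=1}^m\Phi(x_i),\qquad\text{where}\quad\Phi(y)=\Bigl|\frac1J\sum_{j=0}^{J-1}e^{2\pi ijy}\Bigr|^2\le\frac1{(2J\|y\|)^2}
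\]
and $\|y\|$ is the distance from $y$ to $\Z$.

If $t\le J^{1/2}$, then $\sum_{y\in\frac1t\Z/\Z}\Phi(y)\le1+t^2/J^2\le1+1/J$. So the non-zero $x$ of order $t$ contribute $O_m(1/J)$. All such $t$ together contribute $O_m(J^{-1/2})$.

The function $c$ is constant on $U$-orbits. If $x$ has order $t$, its orbit has at least $\varphi(t)/g\gg t^{4/5}/g$ elements. Hence $|c(x)|\ll g^{1/2}J^{-1/5}$ when $t>J^{1/2}$. Since $J\le n$, Parseval's identity gives $\sum_{y\in\frac1n\Z/\Z}\Phi(y)=n/J$. This yields the second term.
\end{proof}

\subsection{The main estimate}
Let $\Delta(M)$ be the proportion of $\mu\in\Xi^*(M)$ with $L(\lambda\mu_K,0)=0$. Put
\[
\theta=\frac1{5(d+2)} .
\]

\begin{thm}\label{thm:main}
For $M\ge1$ and $Y\ge2$, let $\mathcal P$ be the set of split primes $p\nmid N_1M$ with $Y<p\le2Y$. For every $\varepsilon>0$ we have
\[
\sum_{p\in\mathcal P}\Delta(pM)\ll_\varepsilon M^\varepsilon\,Y^{1-\theta/2}.
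\]
\end{thm}

\begin{proof}
Fix $\nu\in\Xi^*(M)$. For $p\in\mathcal P$ put
\[
Z_p=\bigl\{a\in(\Z/n_p)^{d+1}:L\bigl(\lambda(\nu\,\omega_p(\xi^a))_K,0\bigr)=0\bigr\},\qquad\Delta_p(\nu)=\frac{\#Z_p}{n_p^{d+1}}.
\]
By Lemma~\ref{lem:coord}, $\Delta(pM)$ is the average of $\Delta_p(\nu)$ over $\nu$. It suffices to prove the stated bound for $\sum_p\Delta_p(\nu)$, uniformly in $\nu$.

\step{Discarding some primes}
Let $e$ be the order of $\nu$, so that $e\ll M^{2d}$. Fix $f$ with $H\cap\Q^{\mathrm{ab}}\subset\Q(\mu_f)$, and put $g_p=\gcd(n_p,ef)$. The integer $ef$ has $O_\varepsilon(M^\varepsilon)$ divisors. A given $g$ divides $n_p$ for at most $2hY/g$ primes $p\le2Y$. Hence the set
\[
\mathcal P'=\{p\in\mathcal P:p\nmid e,\ g_p\le Y^{\theta/2}\}
\]
omits only $O_\varepsilon(M^\varepsilon Y^{1-\theta/2})$ elements of $\mathcal P$. We may restrict the sum to $\mathcal P'$.

\step{Galois stability}
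Let $u\in(\Z/n_p)^\times$ with $u\equiv1\pmod{g_p}$. There is $\tilde u\in\widehat\Z^\times$ congruent to $u$ modulo $n_p$ and to $1$ modulo $ef$. It acts trivially on $H\cap\Q^{\mathrm{ab}}$, so it is the cyclotomic character of some $\tau\in G_H$. This $\tau$ fixes $\lambda$ and $\nu$, and sends $\omega_p(\xi^a)$ to $\omega_p(\xi^{ua})$. By Theorem~\ref{thm:Bl},
\begin{equation}\label{eq:stable}
uZ_p=Z_p .
\end{equation}

Apply Lemma~\ref{lem:equi} with $m=d+1$ and $J=\lfloor Y^{1-\theta}\rfloor$. For $p\in\mathcal P'$, its second error term is bounded by a constant times $Y$ to the power
\[
\frac\theta4+(d+1)\theta-\frac{1-\theta}5=-\frac{11\,\theta}{20}.
\]
Therefore
\begin{equation}\label{eq:beta}
\Delta_p(\nu)\le\beta(Z_p)+O(Y^{-\theta/2})\qquad(p\in\mathcal P').
\end{equation}
The measure $\beta$ on $\Z^{d+1}$ is the same for all these primes.

\step{Divisibility of one algebraic number}
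Fix $a\in\Z^{d+1}\cap[2,2J]^{d+1}$. Put $N=N_1M$ and $\chi=\lambda(\nu\xi^a)_K$. This character is defined modulo $N$, and its type has $w\ge3$ and all $r_\sigma\ge2$. Let $\mathcal P_a$ be the set of $p\in\mathcal P'$ such that $a\bmod n_p$ lies in $Z_p$.

Let $p\in\mathcal P_a$ and $\tau\in G_{H(\mu_{g_p})}$, and put $\iota=\iota_p\circ\tau$. By \eqref{eq:teich} we have $\omega_\iota(\xi^a)=\omega_p(\xi^{ua})$ for a unit $u\equiv1\pmod{g_p}$. So \eqref{eq:stable} shows that
\[
\chi'=\lambda\bigl(\nu\,\omega_\iota(\xi^a)\bigr)_K
\]
satisfies $L(\chi',0)=0$. The characters $\chi$ and $\chi'$ take values in $H(\mu_e,\mu_{n_p})$, which is unramified at $p$, and $\iota\chi\equiv\iota\chi'\pmod p$. Proposition~\ref{pro:cong} gives
\begin{equation}\label{eq:div}
\iota_p\bigl(\tau(A_N(\chi))\bigr)\in p\,\mathcal O_{\C_p}\qquad\text{for all }\tau\in G_{H(\mu_{g_p})}.
\end{equation}

\step{Counting}
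Let $x\ne0$ be the integral multiple of $A_N(\chi)$ given by Proposition~\ref{pro:height}. Let $T$ be a finite Galois extension of $\Q$ containing $x$ and the fields $H(\mu_{g_p})$ for $p\in\mathcal P_a$. By \eqref{eq:div}, the non-zero integer $\mathrm{Norm}_{T/\Q}(x)$ is divisible by $p^{[T:H(\mu_{g_p})]}$ for each $p\in\mathcal P_a$. Its absolute value is at most $(JN)^{CJ[T:\Q]}$. Hence
\[
\sum_{p\in\mathcal P_a}\frac{\log p}{[H:\Q]\,g_p}\le CJ\log(JN),
\]
and so $\#\mathcal P_a\ll Y^{\theta/2}J\log(2M)\le Y^{1-\theta/2}\log(2M)$. Averaging over $a$, we obtain
\[
\sum_{p\in\mathcal P'}\beta(Z_p)=\sum_a\beta(\{a\})\,\#\mathcal P_a\ll Y^{1-\theta/2}\log(2M).
\]
Together with \eqref{eq:beta}, this proves the theorem.
\end{proof}

\section{Non-vanishing of Artin twists}

By Brauer's theorem we can write $\rho=\sum_jm_j\,\mathrm{Ind}_{G_{K_j}}^{G_F}\psi_j$, with $m_j\in\Z$, fields $F\subset K_j\subset F_\rho$ and characters $\psi_j$ of finite order. Put $\lambda_j=\psi_j\eta_{K_j}$. For every ray class character $\nu$ of $F$,
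\begin{equation}\label{eq:brauer}
L(\rho\otimes\eta\nu,s)=\prod_jL(\lambda_j\nu_{K_j},s)^{m_j}.
\end{equation}
Each $\lambda_j$ is critical with $w=1$, and each $L(\lambda_j\nu_{K_j},s)$ is entire.

\subsection{Artin representations with CM splitting field}

\begin{proof}[Proof of Theorem~$\ref{thm:A}$]
Each $K_j$ lies between two CM fields, so it is a CM field. Let $\Delta_j(M)$ be the proportion $\Delta(M)$ attached to $(K_j,\lambda_j)$. The order of vanishing of $L(\lambda_j\nu_{K_j},s)$ at the centre is $O(\log2M)$ for $\nu\in\Xi(M)$ \cite[Proposition 5.7]{IK}. Since $\Xi(M)$ has bounded index in $\Xi^*(M)$, \eqref{eq:brauer} gives
\[
R(M)\ll\log(2M)\sum_j\Delta_j(M).
\]
Assertion (1) follows from Theorem~\ref{thm:main} with $M=1$, by summing over dyadic intervals.

For (2), fix $0<\alpha<1/8$. Let $\mathcal S$ be the set of split primes in $(X^\alpha,X^{1/4}]$, and put $S=\sum_{p\in\mathcal S}1/p$. By Chebotarev's theorem, $S\gg\log(1/4\alpha)$ for large $X$. Let $v(M)$ be the number of $p\in\mathcal S$ dividing $M$. Expanding the square gives $\sum_{M\le X}(v(M)-S)^2\ll XS$, so only $O(X/S)$ integers $M\le X$ have $v(M)=0$. Only $O(X^{1-\alpha})$ of them are divisible by the square of an element of $\mathcal S$.

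Every other $M\le X$ is of the form $pM'$ with $p\in\mathcal S$ and $p\nmid M'$. Let $Y$ run over the numbers $2^iX^\alpha\le X^{1/4}$ with $i\ge0$. For large $X$, Theorem~\ref{thm:main} bounds the sum of $R(M)$ over these $M$ by a constant times
\[
\log X\sum_Y\ \sum_{M'\le X/Y}X^{\alpha\theta/8}\,Y^{1-\theta/2}\ll X^{1-\alpha\theta/3}.
\]
Hence all but $o(X)$ of them satisfy $R(M)\le X^{-\alpha\theta/4}\le M^{-\alpha\theta/4}$. With $\delta=\alpha\theta/4$, the exceptional set has upper density $O(1/\log(1/4\alpha))$, with a constant independent of $\alpha$. This is at most $\varepsilon$ for small $\alpha$.

Finally, the proportion of $\nu\in\Xi(M)$ with a zero or a pole at the centre is at most $R(M)$. By (2), the set $\{M:R(M)>\varepsilon'\}$ has density zero for each $\varepsilon'>0$. This gives the last assertion.
\end{proof}

\subsection{Arbitrary Artin representations over an imaginary quadratic field}
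Now let $F$ be imaginary quadratic. We identify $F$ with its image under the element of $\Sigma_F$. Let $K$ be \emph{any} finite extension of $F$. The sets $\Sigma_{K,p}$, $\Sigma^c_{K,p}$ and the factor \eqref{eq:eul} are defined as before. We need the following part of the algebraicity and interpolation theorems of \cite[Sections 4 and 5]{KS}.

\begin{thm}[Kings--Sprang]\label{thm:KS}
Let $N\ge3$, and let $\chi$ be a critical Hecke character of $K$ defined modulo $N$. There is $\Omega^\chi\in\C^\times$ such that $L_N(\chi,0)/\Omega^\chi$ is algebraic and the following holds. For all but finitely many split primes $p$ and every $\iota$, there is an $\mathcal O_{\C_p}$-valued measure $\mu$ on the ray class group of $K$ modulo $Np^\infty$ such that:
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\int\chi\,d\mu$ is a unit multiple of $\iota\bigl(\mathrm{Eul}(\chi)L_N(\chi,0)/\Omega^\chi\bigr)$;
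\item $\int\chi'\,d\mu=0$ for every critical $\chi'$ defined modulo $Np$ with $L(\chi',0)=0$.
\end{enumerate}
\end{thm}

If $\nu$ is a ray class character whose conductor is exactly divisible by a prime $\fp$, we write $\nu_\fp$ for its component on $(\fr_F/\fp)^\times$.

\begin{pro}\label{pro:B}
Let $\lambda=\psi\eta_K$ with $\psi$ of finite order, and let $a\ge2$ be an integer. There are only $O(X^{1/2})$ split primes $p\le X$ with the following property: for some embedding $\iota$, inducing the prime $\fp$ of $F$, there is a ray class character $\nu$ of conductor $\fp$ with
\[
\nu_\fp=\omega_\iota(\xi_0)_\fp^{\,a}\qquad\text{and}\qquad L(\lambda\nu_K,0)=0 .
\]
\end{pro}

\begin{proof}
The conductor of $\omega_\iota(\xi_0)$ divides $3\fp$. So $\nu=\nu'\omega_\iota(\xi_0^a)$ with $\nu'$ defined modulo $3$. There are finitely many such $\nu'$, and we fix one. Put $\phi=\eta\nu'\xi_0^a$ and $\chi=\psi\phi_K$, and let $\phi$, $\psi$ and $\eta$ be defined modulo a multiple $N$ of $3$. These characters do not depend on $p$. The type of $\phi$ is $(w,r)$, with $w=1+a\ge3$ and $r\ge0$. Thus $L_N(\chi,0)/\Omega^\chi$ is non-zero, and it is a unit at all places above $p$ when $p$ is large.

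Apply Theorem~\ref{thm:KS} with $\chi'=\lambda\nu_K$, which is congruent to $\chi$ modulo $p$ under $\iota$. It follows that $\iota(\mathrm{Eul}(\chi))$ lies in the maximal ideal $\mathfrak m$ of $\mathcal O_{\C_p}$. As in \eqref{eq:val}, the factors at $\Sigma_{K,p}$ are units. Hence $\iota(\chi(v))\equiv1\pmod{\mathfrak m}$ for some prime $v$ above $\bar\fp$. This forces $r=0$, since otherwise $\iota(\chi(v))\in\mathfrak m$.

Choose $\fa$ in a fixed set of integral ideals prime to $N$ representing the ideal classes, so that $\fa\bar\fp=(\pi)$ is principal. Then $\phi(\bar\fp)$ is $\phi(\fa)^{-1}\pi^{-w}$ times a root of unity of bounded order. Also $\chi(v)=\psi(v)\phi(\bar\fp)^{f_v}$ with $1\le f_v\le[K:F]$. The integer $t=\pi+\bar\pi$ satisfies $t\equiv\pi\pmod\fp$ and $t\ll X^{1/2}$. So there is an integer $b\ge1$, independent of $p$, such that
\[
\iota(y)\in\mathfrak m,\qquad\text{where}\quad y=(\phi(\fa)\,t^w)^b-1 .
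\]
If $y\ne0$, then $p$ divides the numerator of the norm of $y$, which is at most $X^{O(1)}$. Each of the $O(X^{1/2})$ pairs $(\fa,t)$ therefore accounts for $O(1)$ primes $p>X^{1/2}$. The equation $y=0$ holds for only finitely many pairs $(\fa,t)$. For each of them there are $O(X^{1/2})$ elements $\pi\in\fr_F$ of trace $t$ and norm $O(X)$, and $(\fa,\pi)$ determines $p$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:B}$]
We have $\#\mathcal C(X)\asymp X^2/\log X$. Conductors which do not lie above a split prime account for $O(X^{3/2})$ characters. For $\nu$ of conductor $\fp$ above a split prime $p$, let $j(\nu)$ be $p-1$ divided by the order of $\nu_\fp$. It is even for odd $p$, because $\nu_\fp(-1)=1$.

Fix a large prime $\ell$ which is inert in $F$. For a given $\fp$ and $j\mid p-1$ there are $O(X/j)$ characters with $j(\nu)=j$. By the Brun--Titchmarsh inequality, the number of $\nu\in\mathcal C(X)$ with $j(\nu)>\ell$ is
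\[
\ll\sum_{\ell<j\le X^{1/2}}\frac{X^2}{j\,\varphi(j)\log X}+\sum_{j>X^{1/2}}\frac{X^2}{j^2}\ll\frac{X^2}{\ell\log X}+X^{3/2}.
\]
The same bound holds for the number of $\nu$ with $p\equiv1\pmod\ell$.

Let $\nu$ be one of the remaining characters, put $j=j(\nu)$, and let $\iota$ induce $\fp$. Since $\omega_\iota(\xi_0)_\fp$ has order $p-1$, we have $\nu_\fp=\omega_\iota(\xi_0)_\fp^{\,ju}$ for some $u\in(\Z/(p-1))^\times$. The image of $G_F$ in $(\Z/(p-1))^\times$ is either the whole group or the kernel of the quadratic character of $F$. So it contains $u$ or $u/\ell$. By \eqref{eq:teich}, applied to the values $\xi_0((\alpha))=\alpha^{-1}\in F$, we can replace $\iota$ by $\iota\circ\tau$ with $\tau\in G_F$ so that
\[
\nu_\fp=\omega_\iota(\xi_0)_\fp^{\,a}\qquad\text{with }a\in\{j,j\ell\}\subset[2,\ell^2].
\]
By Proposition~\ref{pro:B}, some factor of \eqref{eq:brauer} vanishes at $s=0$ for only $O_\ell(X^{3/2})$ of these characters. The upper limit of the exceptional proportion is thus $O(1/\ell)$. Now let $\ell\to\infty$.
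\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:C}$]
By the theory of complex multiplication, $L(B/F,s+1)$ is a product of $2\dim B$ functions $L(\eta,s)$. Each $\eta$ has type $(1,0)$ for some CM type of $F$. The Galois closure of $K$ is a CM field, so Theorem~\ref{thm:A} applies to each $\eta$ with $\rho=\mathrm{Ind}_{G_K}^{G_F}\mathbf 1$. The order in (1) is at most $\#\Xi(M)$ times the sum of the corresponding numbers $R(M)$. This proves (1), after decreasing $\delta$.

Similarly $L(E/K,s+1)$ is a product of two functions $L(\psi\eta_K,s)$, with $\psi$ of finite order and $\eta$ of type $(1,0)$ for one of the two CM types of $F$. Apply Theorem~\ref{thm:B} to $\rho=\mathrm{Ind}_{G_K}^{G_F}\psi$.
\end{proof}

\appendix
\section{Denominators of critical Hecke $L$-values}\label{app}

The integrality of $A_N(\chi)$ at good ordinary primes is part of the theory of $p$-adic Hecke $L$-functions. Proposition~\ref{pro:height} requires a cruder bound, but one which is valid at all primes and uniform in $\chi$. We derive it from the method of Damerell and Shimura. Let $K$ be a CM field of degree $2n$, with $\Sigma_K$ and $C_\sigma$ as in Section~\ref{sec:2}.

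\begin{thm}\label{thm:den}
Let $\chi$ be a Hecke character of $K$ defined modulo $N\ge3$, of type $(w,\sr)$ with $w\ge3$ and all $r_\sigma\ge0$. Put $k=w+|\sr|$. There is a positive integer $D\le N^{O(k)}$ such that $D\,A_N(\chi)\in\Zb$. The implied constant depends only on $K$, $\Sigma_K$ and the $C_\sigma$.
\end{thm}

Let $\fo$, $\mathfrak d$ and $D_+$ be the ring of integers, the different and the discriminant of $K^+$. Identify $\Sigma_K$ with the set of real embeddings of $K^+$. Choose $z_0\in K$ with $\mathrm{Im}\,\sigma(z_0)>0$ for all $\sigma\in\Sigma_K$, and regard it as a point of the product $\mathfrak H^n$ of upper half planes.

For $\mathsf k\in\Z^{\Sigma_K}$, let $\cM_{\mathsf k}$ be the group of holomorphic modular forms $f$ of weight $\mathsf k$, for some congruence subgroup of $\mathrm{SL}_2(\fo)$, such that $f|\gamma$ has Fourier coefficients in $\Zb$ for every $\gamma\in\mathrm{SL}_2(\fo)$. Put
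\[
\vartheta_\sigma=\frac1{2\pi i}\frac\partial{\partial z_\sigma},\qquad Y_\sigma=\frac1{2\pi i(z_\sigma-\bar z_\sigma)},
\]
so that $\vartheta_\sigma Y_\sigma=-Y_\sigma^2$. The Maass--Shimura operator $\delta_\sigma=\vartheta_\sigma+k_\sigma Y_\sigma$ takes weight $\mathsf k$ to weight $\mathsf k+2\sigma$, and commutes with the action of $\mathrm{SL}_2(\fo)$. For a function $f$ of weight $\mathsf k$ put
\[
[f]=f(z_0)\prod_\sigma(2\pi i/C_\sigma)^{k_\sigma}.
\]
We use two standard facts \cite{Sh}, \cite[Chapters I and II]{Ka}. The numbers $[f]$ and $[\delta_\sigma f]$ are algebraic for $f\in\cM_{\mathsf k}$. The group $\cM_{\kappa\st}$ spans the space of all forms of parallel weight $\kappa$.

\begin{lem}\label{lem:par}
There is an integer $D_0\ge1$ such that $D_0^\kappa[f]\in\Zb$ for all $\kappa\ge1$ and $f\in\cM_{\kappa\st}$.
\end{lem}

\begin{proof}
The $j$-th elementary symmetric function of the finitely many forms $f|\gamma$ lies in $\cM_{j\kappa\st}$ and has level one. Since $[f]$ is a root of the corresponding monic polynomial, we may assume that $f$ has level one.

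Then $f$ is a section of the $\kappa$-th power of the determinant of the Hodge bundle, on the complex fibre of a moduli stack of polarised Hilbert--Blumenthal abelian varieties. Take the integral model of Deligne and Pappas \cite{DP}. It is flat over $\Z$, with normal and geometrically irreducible fibres. By the $q$-expansion principle \cite{Ra}, $D_+^\kappa f$ is defined on its smooth locus over the ring of integers of a number field. The complement of that locus has codimension at least two, so the section extends to the whole model by normality.

The abelian variety $\C^n/(\fo z_0+\fo)$ has complex multiplication. It thus has potentially good reduction everywhere, and defines a $\Zb$-point of the model. The value of $D_+^\kappa f$ at this point is integral with respect to a generator of the determinant of the Hodge bundle. That generator is a fixed algebraic multiple of $\bigwedge_\sigma C_\sigma du_\sigma$.
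\end{proof}

\begin{lem}\label{lem:der}
There is an integer $D_1\ge1$ such that $(D_1N)^{w+|\sr|}[\delta^{\sr}f]\in\Zb$ for all $w\ge1$, all $\sr\ge0$ and all $f\in\cM_{w\st}$ of level $\Gamma(N)$.
\end{lem}

\begin{proof}
Forms of large parallel weight embed $\Gamma(3)\backslash\mathfrak H^n$ in projective space. So we can fix $\kappa\ge1$ and forms $h,f_\sigma\in\cM_{\kappa\st}$ with $h(z_0)\ne0$ and $\vartheta_\sigma(f_\sigma/h)(z_0)\ne0$. After scaling, all the series $\vartheta_\sigma(h|\gamma)$ and $\vartheta_\sigma(f_\sigma|\gamma)$ have coefficients in $\Zb$. Put
\[
g_\sigma=h\,\vartheta_\sigma f_\sigma-f_\sigma\vartheta_\sigma h\in\cM_{2\kappa\st+2\sigma},\qquad Q_\sigma=\delta_\sigma h=\vartheta_\sigma h+\kappa hY_\sigma .
\]
The numbers $[h]$, $[g_\sigma]$ and $[Q_\sigma]$ are algebraic, and $[h]$ and $[g_\sigma]$ are non-zero.

The Fourier exponents of $f|\gamma$ lie in $(N\mathfrak d)^{-1}$. Hence $G=(ND_+)^{|\sr|}\delta^{\sr}f$ is a polynomial in the $Y_\sigma$, of degree at most $r_\sigma$ in $Y_\sigma$, whose coefficients are Fourier series over $\Zb$. The same is true of each $G|\gamma$. Substituting $\kappa hY_\sigma=Q_\sigma-\vartheta_\sigma h$, we get
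\begin{equation}\label{eq:expand}
(\kappa h)^{|\sr|}G=\sum_{0\le\sj\le\sr}G_{\sj}\,Q^{\sj},
\end{equation}
where the $G_{\sj}$ are holomorphic Fourier series over $\Zb$. Such an expansion is unique, because the $Y_\sigma$ are algebraically independent over the meromorphic functions on $\mathfrak H^n$. Apply $\gamma$ to \eqref{eq:expand}, and compare with the same construction for $f|\gamma$ and $h|\gamma$. This shows that
\[
G_{\sj}\in\cM_{(w+\kappa|\sr-\sj|)\st+2(\sr-\sj)} .
\]
The form $G_{\sj}\prod_\sigma g_\sigma^{|\sr|-r_\sigma+j_\sigma}$ has parallel weight $O(w+|\sr|)$, so Lemma~\ref{lem:par} applies to it. Now evaluate \eqref{eq:expand} at $z_0$. The fixed algebraic numbers $[g_\sigma]^{-1}$, $[\kappa h]^{-1}$ and $[Q_\sigma]$ occur with exponents at most $|\sr|$, and the lemma follows.
\end{proof}

Let $N\ge3$ and $w\ge3$, and let $U_N$ be the group of totally positive units of $\fo$ congruent to $1$ modulo $N$. For $x\in(\fo/N)^2$ consider the Eisenstein series of level $\Gamma(N)$
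\[
E_x(z)=\frac{\Gamma(w)^n}{(2\pi i)^{nw}}\sum_{(u,v)}(uz+v)^{-w\st},
\]
where $(u,v)$ runs over the non-zero elements of $\fo^2$ congruent to $x$, modulo $U_N$.

\begin{lem}\label{lem:eis}
There is a positive integer $D_2\le N^{O(w)}$ with $D_2E_x\in\cM_{w\st}$ for all $x$.
\end{lem}

\begin{proof}
Since $E_x|\gamma=E_{x\gamma}$, it suffices to treat the expansions at infinity. By Poisson summation, each non-constant coefficient is $N^{-n}D_+^{-1/2}$ times a finite sum of terms $\zeta\cdot\mathrm{Norm}(y)^{w-1}$, with $\zeta$ a root of unity and $y\in(N\mathfrak d)^{-1}$. It becomes integral after multiplication by $(N^nD_+)^w$.

By Hecke's functional equation, the constant term multiplied by $2^n(N^nD_+)^w$ is a $\Zb$-linear combination of partial zeta values $\zeta(\mathcal K,1-w)$. Here $\mathcal K$ runs over the narrow ray classes of $K^+$ modulo divisors of $N$. For a positive integer $c\equiv1\pmod N$, the ideal $(c)$ is trivial in all these ray class groups. The theorem of Deligne and Ribet \cite{DR} then gives
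\[
(c^{nw}-1)\,\zeta(\mathcal K,1-w)\in\Z[1/c].
\]
The integers $1+N$ and $1+2N$ are coprime. So $((1+N)^{nw}-1)((1+2N)^{nw}-1)$ is a common denominator of these zeta values.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:den}$]
Put $\Lambda=\fo z_0+\fo$. Fix representatives $\fa\subset\Lambda$ of the ideal classes of $K$, and an integer $t\ge1$ with $t\Lambda\subset\fa$ for all of them. For $\alpha\in\Lambda$ put
\[
\varphi_\fa(\alpha)=\chi(\alpha\fa^{-1})\,\alpha^{w\st+\sr}\,\bar\alpha^{-\sr}
\]
if $\alpha\fa^{-1}$ is integral and prime to $N$, and put $\varphi_\fa(\alpha)=0$ otherwise. By \eqref{eq:type}, this function is periodic modulo $N\fa$, hence modulo $tN\Lambda$. Let $h_K$ be the class number, and write $\fa^{h_K}=(\alpha_0)$. The $h_K$-th power of a non-zero value of $\varphi_\fa$ is $\alpha_0^{w\st+\sr}\bar\alpha_0^{-\sr}$ times a root of unity. So the values of $\varphi_\fa$ have a common denominator at most $\exp(O(k))$.

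We use the series $E_x$ of level $tN$, and identify $(\fo/tN)^2$ with $\Lambda/tN\Lambda$. In each variable,
\[
\delta^r(uz+v)^{-w}=\frac{\Gamma(w+r)}{\Gamma(w)}\cdot\frac{(u\bar z+v)^r}{(2\pi i)^r(z-\bar z)^r(uz+v)^{w+r}} .
\]
On the other hand,
\[
(\fr_K^\times:U_{tN})\,L_N(\chi,0)=\sum_\fa\ \sum_{\alpha\in(\Lambda\setminus0)/U_{tN}}\varphi_\fa(\alpha)\,\bar\alpha^{\sr}\alpha^{-w\st-\sr},
\]
and the sum converges absolutely. Comparing with \eqref{eq:A}, we obtain
\[
(\fr_K^\times:U_{tN})\,A_N(\chi)=(z_0-\bar z_0)^{\sr}\sum_\fa\ \sum_{x\in\Lambda/tN\Lambda}\varphi_\fa(x)\,[\delta^{\sr}E_x].
\]
The index on the left is $O(N^n)$. By Lemmas~\ref{lem:der} and~\ref{lem:eis}, the numbers $[\delta^{\sr}E_x]$ have a common denominator at most $N^{O(k)}$. This proves the theorem.
\end{proof}

\begin{thebibliography}{BHTY}

\bibitem[Bl]{Bl} D.~Blasius, \emph{On the critical values of Hecke $L$-series}, Ann.\ of Math.\ (2) \textbf{124} (1986), 23--63.

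\bibitem[BHTY]{BHTY} A.~Burungale, W.~He, Y.~Tian and X.~Ye, \emph{Mod $\ell$ non-vanishing of self-dual Hecke $L$-values over CM fields and applications}, arXiv:2508.19706.

\bibitem[Ch]{Ch} G.~Chinta, \emph{Analytic ranks of elliptic curves over cyclotomic fields}, J.\ Reine Angew.\ Math.\ \textbf{544} (2002), 13--24.

\bibitem[De]{De} P.~Deligne, \emph{Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales}, Proc.\ Sympos.\ Pure Math.\ \textbf{33}, Part 2 (1979), 313--346.

\bibitem[DP]{DP} P.~Deligne and G.~Pappas, \emph{Singularit\'es des espaces de modules de Hilbert, en les caract\'eristiques divisant le discriminant}, Compositio Math.\ \textbf{90} (1994), 59--79.

\bibitem[DR]{DR} P.~Deligne and K.~Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent.\ Math.\ \textbf{59} (1980), 227--286.

\bibitem[DJR]{DJR} M.~Dimitrov, F.~Januszewski and A.~Raghuram, \emph{$L$-functions of $\mathrm{GL}_{2n}$: $p$-adic properties and non-vanishing of twists}, Compos.\ Math.\ \textbf{156} (2020), 2437--2468.

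\bibitem[FKK]{FKK} J.~Fearnley, H.~Kisilevsky and M.~Kuwata, \emph{Vanishing and non-vanishing Dirichlet twists of $L$-functions of elliptic curves}, J.\ Lond.\ Math.\ Soc.\ (2) \textbf{86} (2012), 539--557.

\bibitem[Gr]{Gr} R.~Greenberg, \emph{On the Birch and Swinnerton-Dyer conjecture}, Invent.\ Math.\ \textbf{72} (1983), 241--265.

\bibitem[HO]{HO} T.~Hara and T.~Ochiai, \emph{On the $p$-adic $L$-function and Iwasawa Main Conjecture for an Artin motive over a CM field}, arXiv:2407.06983.

\bibitem[HT]{HT} H.~Hida and J.~Tilouine, \emph{Anti-cyclotomic Katz $p$-adic $L$-functions and congruence modules}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ (4) \textbf{26} (1993), 189--259.

\bibitem[IK]{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer.\ Math.\ Soc.\ Colloq.\ Publ.\ \textbf{53}, 2004.

\bibitem[Ka]{Ka} N.~M.~Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent.\ Math.\ \textbf{49} (1978), 199--297.

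\bibitem[KS]{KS} G.~Kings and J.~Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, Ann.\ of Math.\ (2) \textbf{202} (2025), 1--109.

\bibitem[KN]{KN} D.~Kriz and A.~C.~Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.

\bibitem[Ku]{Ku} H.-U.~Kufner, \emph{Deligne's conjecture on the critical values of Hecke $L$-functions}, arXiv:2406.06148.

\bibitem[RY]{RY} M.~Radziwi\l\l\ and L.~Yang, \emph{Non-vanishing of twists of $\mathrm{GL}_4(\mathbb A_\Q)$ $L$-functions}, arXiv:2304.09171.

\bibitem[Ra]{Ra} M.~Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math.\ \textbf{36} (1978), 255--335.

\bibitem[Ro]{Ro} D.~E.~Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent.\ Math.\ \textbf{75} (1984), 409--423.

\bibitem[Sc]{Sc} N.~Schappacher, \emph{Periods of Hecke characters}, Lecture Notes in Math.\ \textbf{1301}, Springer, 1988.

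\bibitem[Sh]{Sh} G.~Shimura, \emph{On some arithmetic properties of modular forms of one and several variables}, Ann.\ of Math.\ (2) \textbf{102} (1975), 491--515.

\bibitem[YZ]{YZ} T.~Ye and X.~Zhuang, \emph{Nonvanishing of ray class $L$-functions}, arXiv:2609.18220.

\end{thebibliography}
\end{document}
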